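\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ptl}{\partial}
\newcommand{\sgm}{\sigma}
\newcommand{\ad}{\mathop{\rm ad}}
\newcommand{\spn}{\mathop{\rm span}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bD}{{\bf D}}
\newcommand{\psp}{\par\vspace{0.35cm}}
\begin{document}

\begin{center}{\LARGE \bf Scalar Hamiltonian Operators\\[0.2cm] of Arbitrary Order}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
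\vspace{0.3cm}

\begin{center}{\Large \bf Abstract}\end{center}

{\small We shall classify the Hamiltonian operators in one dependent variable, of any order and with arbitrary nonlinear coefficients, up to local contact transformations. Apart from the quasiconstant and the Virasoro operators, they correspond to certain pairs of a metric Lie algebra and an isotropic plane. In order at least 13, the pairs give three explicit series and three exceptional families, of orders 13, 15 and 17, which come from $B_2$ and $G_2$. Moreover, we shall prove the conjecture of De Sole, Kac and Wakimoto on translation invariant operators.}

\section{Introduction}

Gel'fand and Dorfman [GD] began the study of Hamiltonian operators through the algebraic structures hidden in their coefficients. Operators that are linear in the fields are the same as conformal algebras. Those of first order are governed by the Gel'fand-Dorfman bialgebras, which were constructed and classified in several cases by Xu [X]. When the order is arbitrary and the coefficients are nonlinear, the classification has been open even for a single field. In this paper, we shall solve this scalar problem.

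The ground field is $\C$. Let $x,\,u=u_0,\,u_1,\,u_2,...$ be the jet coordinates of a function $u(x)$. Denote by $\cO_s$ the ring of germs, at a fixed point, of holomorphic functions of $x,u_0,...,u_s$, and let $\cO=\bigcup_s\cO_s$. Set
\begin{equation}
\ptl_i={\ptl\over\ptl u_i},\qquad D=\ptl_x+\sum_{i\geq0}u_{i+1}\ptl_i,\qquad \delta_\phi=\sum_{i\geq0}D^i(\phi)\ptl_i.
\end{equation}
The symbol $\int$ means the class modulo total derivatives. A {\it test function} is an additional differential indeterminate, killed by all $\ptl_i$. A skew-adjoint operator $H=\sum_{j=0}^Nf_jD^j$ with $f_j\in\cO$ and $f_N\neq0$ is called {\it Hamiltonian} if
\begin{equation}\label{jac}
\int\big(\zeta\,\delta_{H\xi}(H)\eta+\xi\,\delta_{H\eta}(H)\zeta+\eta\,\delta_{H\zeta}(H)\xi\big)=0
\end{equation}
for test functions $\xi,\eta,\zeta$. Its order $N=2n+1$ is odd. It is {\it quasiconstant} if the $f_j$ depend only on $x$, and {\it translation invariant} if they do not depend on $x$.

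A {\it contact transformation} is a local change $(x,u,u_1)\mapsto(\tilde x,\tilde u,\tilde u_1)$ with $d\tilde u-\tilde u_1d\tilde x=\rho\,(du-u_1dx)$. It takes Hamiltonian operators to Hamiltonian operators (cf. [AV], [M], [DKW]) by
\begin{equation}\label{cont}
\tilde H=\rho\circ H\circ\rho\,D(\tilde x),\qquad\mbox{so that}\qquad\tilde f_N=\rho^2f_N\,D(\tilde x)^{N+1}.
\end{equation}
Two operators are {\it equivalent} if they are so related on some nonempty open set of jets. All our results are local and hold near generic points. Thus we shall freely move the base point slightly, in order to make finitely many nonzero functions invertible.

The operators of orders 1, 3 and 5 were classified in the works of Vinogradov [Vi], Gel'fand and Dorfman [GD], Astashov [A], Astashov and Vinogradov [AV], Mokhov [M], Olver [O] and Cooke [C]. With the help of a computer, De Sole, Kac and Wakimoto [DKW] treated further low orders, including 7, 9 and 11, and gave a conjectural answer for arbitrary order. In particular, they conjectured that a translation invariant Hamiltonian operator of order at least 7 is equivalent either to a quasiconstant one or to a linear combination of the operators
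\begin{equation}
H^{(j,0)}=D^2\circ(u^{-1}D)^{j-3}\circ D,\qquad j=3,5,7,...
\end{equation}
(see also [Vo]).

A {\it metric Lie algebra} is a finite-dimensional Lie algebra $\g$ with a nondegenerate invariant symmetric bilinear form $\la\cdot,\cdot\ra$. Suppose $\dim\g=N=2n+1\geq5$. For a plane $\Pi\subset\g$, set
\begin{equation}
\Pi_1=\Pi,\qquad\Pi_{j+1}=\Pi_j+[\Pi,\Pi_j].
\end{equation}
We call the pair $(\g,\Pi)$ {\it admissible} if $\dim\Pi_j=j+1$ for $j\leq n$, the space $\Pi_{n-1}$ is isotropic, and $\Pi_n$ is not. Take a basis $X,Y$ of $\Pi$, and put $a=X+xY$ and $\nabla=D+u\ad a$. We shall see that there is a unique operator $H(\g,\Pi)=\sum_{j=0}^Nf_jD^j$ such that
\begin{equation}\label{def}
\sum_{j=0}^Nf_j\nabla^ja=0,\qquad f_N\,\la a,\nabla^{N-1}a\ra=1.
\end{equation}
Our first result holds in every order.
\psp

{\bf Theorem 1.1}. {\it Every Hamiltonian operator is equivalent to a quasiconstant operator, to a Virasoro operator $c(D^3+2uD+u_1)$ with $0\neq c\in\C$, or to $H(\g,\Pi)$ for an admissible pair. Conversely, every $H(\g,\Pi)$ is Hamiltonian, and two such operators are equivalent if and only if their pairs are isomorphic.}
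\psp

For the explicit list, write $d=u^{-1}D$ and let $Q^*$ denote the adjoint of an operator $Q$. Products below are compositions.
\psp

{\bf Theorem 1.2}. {\it Up to equivalence, the Hamiltonian operators of order $N\geq13$ are exactly the following:}

(a) {\it the quasiconstant skew-adjoint operators;}

(b) {\it $D\,u\,P(d)\,D$, where $P$ is an odd polynomial of degree $N-2$;}

(c) {\it $Q^*u\,(d-kx)(d-(k-1)x)\cdots(d+kx)\,Q$, where $N=2k+5$ and $Q=dD-xD+1$;}

(d) {\it $Q^*u\,G_{2k+1}Q$, where $N=2k+7$, $Q=d^2D-4xD+2$, and}
$$G_0=1,\qquad G_1=d,\qquad G_{i+1}=dG_i-i(2k+1-i)xG_{i-1};$$

(e) {\it the nonzero multiples of three operators $H(\g,\Pi)$ of orders $13$, $15$, $17$, for which $\g=B_2\oplus A_1$, $G_2\oplus\C$, $G_2\oplus A_1$, respectively.}
\psp

{\bf Theorem 1.3}. {\it A translation invariant Hamiltonian operator of order at least $7$ is equivalent to a quasiconstant operator or to a linear combination of the $H^{(j,0)}$.}
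\psp

The operators (b) are the linear combinations of the $H^{(j,0)}$. Series built from factors like those in (c) and (d) also occur in [DKW], and we claim no novelty for them. What is new is that the list is complete. We have not met the two $G_2$ operators in the literature. For $N\leq11$, we do not redo the explicit lists.

Several tools are borrowed. The bracket on covectors in Section 2 goes back to Gel'fand and Dorfman (cf. [D]). Proposition 3.1 is a Dirac reduction of a current algebra, in the spirit of Drinfeld and Sokolov [DS]. Double extensions are taken from Medina and Revoy [MR]. Lemma 4.1 is due to Vergne [Ve], and the estimate in Lemma 4.3 imitates the spectral radius argument of Christol and Dwork [CD].

The paper is organized as follows. In Section 2, we attach a metric Lie algebra and a connection to any Hamiltonian operator. Section 3 contains the constructions. Theorems 1.1, 1.2 and 1.3 are proved in Sections 4, 5 and 6, respectively.

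\section{The Isotropy Algebra}

In this section, $H$ is a Hamiltonian operator of order $N$ with invertible leading coefficient $f=f_N$. We shall show that $H$ comes from a connection with values in an $N$-dimensional metric Lie algebra.

Define a skew-symmetric bidifferential operator by
\begin{equation}\label{B}
B(\xi,\eta)=\sum_i(-D)^i(\eta\,\ptl_i(H)\xi),\qquad\mbox{so that}\quad\int\phi B(\xi,\eta)=\int\eta\,\delta_\phi(H)\xi.
\end{equation}
Fix an upper bound $m$ for its total order in $\xi,\eta$. Identity (\ref{jac}) is equivalent to
\begin{equation}\label{J1}
HB(\xi,\eta)=\delta_{H\xi}(H)\eta-\delta_{H\eta}(H)\xi.
\end{equation}
It is well known that $[\xi,\eta]=\delta_{H\xi}\eta-\delta_{H\eta}\xi+B(\xi,\eta)$ is then a Lie bracket on $\cO$, and that $\xi\mapsto\delta_{H\xi}$ is a homomorphism (cf. [D]).

We pass to jets of $\xi$. Let $\cL$ be the $\cO$-module of all sequences $\sgm=(\sgm_0,\sgm_1,...)$ in $\cO$. A differential expression in $\xi$ is evaluated on $\sgm$ by substituting $\sgm_i$ for $\xi^{(i)}$. Set
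\begin{gather}
\pi(\sgm)=\sum_i(D^iH\xi)(\sgm)\,\ptl_i,\qquad(\nabla\sgm)_i=D\sgm_i-\sgm_{i+1},\\
[\sgm,\tau]_i=\pi(\sgm)\tau_i-\pi(\tau)\sgm_i+(D^iB)(\sgm,\tau).
\end{gather}
Adjoin a generator $\bD$ with $\pi(\bD)=D$ and $[\bD,\sgm]=\nabla\sgm$. Then $\cO\bD\oplus\cL$ is a Lie algebroid: the bracket is a Lie bracket with the Leibniz rule, and $\pi$ is a homomorphism. Indeed, the defects of these identities are $\cO$-multilinear, and each of their components involves only finitely many components of the arguments. So it suffices to check them on $\bD$ and on the sequences $J\xi=(\xi,D\xi,D^2\xi,...)$. There they follow from $\nabla J\xi=0$, $\pi(J\xi)=\delta_{H\xi}$ and $[J\xi,J\eta]=J[\xi,\eta]$. We shall often use that
\begin{equation}\label{van}
\begin{array}{c}(D^lB)(\sgm,\tau)=0\quad\mbox{if }\sgm_i=0\mbox{ for }i<p,\\ \tau_i=0\mbox{ for }i<q,\mbox{ and }p+q>m+l.\end{array}
\end{equation}

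The kernel $\cE\subset\cL$ of $\pi$ is a free $\cO$-module with the coordinates $\sgm_0,...,\sgm_{N-1}$. Let $v\in\cE$ have the coordinates $(0,...,0,1/f)$. Let $T_j\in\cL$ be the element with $\pi(T_j)=\ptl_j$ whose first $N$ components vanish. Then its first $N+j$ components vanish. Comparing the images under $\pi$ and the first $N$ components, we get
\begin{equation}\label{TD}
[T_j,\bD]=T_{j-1}\quad\mbox{for }j\geq1,\qquad[T_0,\bD]=v.
\end{equation}
The elements $e_i=\nabla^iv$ with $0\leq i<N$ form a basis of $\cE$, and
\begin{equation}
\cF_i=\spn\nolimits_{\cO}(e_0,...,e_i)=\{\sgm\in\cE\mid\sgm_l=0\mbox{ for }l<N-1-i\}.
\end{equation}

Define a symmetric bidifferential operator by $D\la\xi,\eta\ra=\xi H\eta+\eta H\xi$. Its part of highest total order is $f\sum_{i+j=N-1}(-1)^i\xi^{(i)}\eta^{(j)}$. It gives a $\nabla$-invariant form on $\cE$ with $\la v,\sgm\ra=\sgm_0$. By induction, $\la e_i,\sgm\ra=\sgm_i$ for all $i$. Therefore
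\begin{equation}\label{gram}
\sum_{j=0}^Nf_je_j=0,\qquad\la e_i,e_j\ra=\left\{\begin{array}{ll}0&\mbox{if }i+j<N-1,\\(-1)^j/f&\mbox{if }i+j=N-1.\end{array}\right.
\end{equation}
In particular, $\cF_i^\perp=\cF_{N-2-i}$.

The form is also invariant under $\cL$. To see this, let
$$\Phi=\delta_{H\zeta}\la\xi,\eta\ra-\la B(\zeta,\xi),\eta\ra-\la\xi,B(\zeta,\eta)\ra.$$
By (\ref{J1}),
$$D\Phi=\eta\,\delta_{H\xi}(H)\zeta+\xi\,\delta_{H\eta}(H)\zeta-B(\zeta,\xi)H\eta-B(\zeta,\eta)H\xi.$$
Modulo the differential ideal generated by $H\xi$ and $H\eta$, we thus have $D\Phi=0$. Since $\Phi$ is linear in the free test function $\zeta$, it vanishes modulo this ideal. This is the required invariance.
\psp

{\bf Proposition 2.1}. {\it There are a metric Lie algebra $\g$, an integer $s\geq0$ and $A\in\cO_s\otimes\g$ such that $\cE=\cO\otimes\g$, with its bracket and form, and}
\begin{equation}\label{EL}
\nabla=D+\ad A,\qquad v=\sum_{j=0}^s(-\nabla)^j\ptl_jA.
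\end{equation}
{\it Either $2\leq2s\leq m-N$, or $s=0$ and $T_0$ acts on $\cO\otimes\g$ as $\ptl_0$. If a function $\xi(x)$ satisfies $H\xi=0$ identically, then $J\xi$ lies in the center of $\g$.}
\psp

{\it Proof}. The element $[T_i,T_j]$ lies in $\cE$, and by (\ref{van}) it vanishes for $i+j\geq m-N$. Let $s\geq0$ be minimal such that all $T_j$ with $j\geq s$ commute. If $s\geq1$, then $[T_{s-1},T_j]\neq0$ for some $j\geq s$, and so $2s\leq m-N$.

Set $T_x=\bD-\sum_ju_{j+1}T_j$, which makes sense componentwise and satisfies $\pi(T_x)=\ptl_x$. By (\ref{van}) and (\ref{TD}), a $T_i$ with large $i$ commutes with $T_x$, with all $T_j$ and with $e_0,...,e_{N-1}$. Hence for large $M$, the $\cO_M$-span of $T_x,T_0,...,T_M,e_0,...,e_{N-1}$ is a Lie algebroid on a polydisc of finite dimension, and the $T_i$ with $i>M$ commute with it.

In this algebroid, commuting lifts of some of the coordinate vector fields define a flat partial connection. Restrict a lift of one more coordinate field to a transversal slice, and extend it by parallel transport. This enlarges the commuting family. Starting from $T_s,...,T_M$, we obtain commuting lifts $Z_x,Z_0,Z_1,...$ of all coordinate fields, with $Z_j=T_j$ for $j\geq s$. The elements of $\cE$ that commute with all of them form a Lie algebra $\g$, and $\cE=\cO\otimes\g$. By invariance, the form is constant and invariant on $\g$.

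Write $\bD=Z_x+\sum_ju_{j+1}Z_j+A$ and $T_j=Z_j+\theta_j$, where $A,\theta_j\in\cE$. Now (\ref{TD}) reads
$$\theta_{j-1}=\ptl_jA-\nabla\theta_j\quad\mbox{for }j\geq1,\qquad v=\ptl_0A-\nabla\theta_0.$$
Since $\theta_j=0$ for $j\geq s$, we get $A\in\cO_s\otimes\g$ and (\ref{EL}). Finally, $H\xi(x)=0$ implies $B(\xi,\cdot)=0$ by (\ref{B}). So $J\xi$ commutes with the whole algebroid.$\qquad\Box$
\psp

{\bf Remark 2.2}. At a point, $\cE$ is the space of formal solutions of the linear equation $H\xi=0$. Its bracket is $B$, and its flag is given by the order of vanishing. Under a transformation $\tilde x=\varphi(x),\ \tilde u=U(x,u)$, the solutions correspond by $\xi=\varphi'U_u\tilde\xi$, and $\eta H\xi\,dx$ is unchanged. Varying the factor $U_u$ produces only terms that contain $H\xi$ or $H\eta$. Hence the bracket, the form and the flag are preserved, and $v=\varphi'U_u\tilde v$.

\section{Constructions}

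Let $\g$ be a metric Lie algebra of dimension $N=2n+1$, and let $a(x)$ be a curve in $\g$. Put $\nabla=D+u\ad a$ and $e_i=\nabla^ia$. Assume that $\la e_i,e_j\ra=0$ for $i,j<n$ and $\la e_n,e_n\ra\neq0$. By differentiation, $\la e_i,e_j\ra=0$ for $i+j<N-1$, and $\la e_i,e_{N-1-i}\ra=\pm\la e_n,e_n\ra$. So $e_0,...,e_{N-1}$ is a basis, and (\ref{def}) defines an operator $H_a$.
\psp

{\bf Proposition 3.1}. {\it The operator $H_a$ is Hamiltonian. Its algebra $\cE$ is $\cO\otimes\g$, with $v=a$ and the given $\nabla$.}
\psp

{\it Proof}. Define $\theta(\xi)$ by $\la e_j,\theta(\xi)\ra=D^j\xi$ for $j<N$. Then $\la e_j,\nabla\theta(\xi)\ra$ vanishes for $j<N-1$ and equals $H_a\xi/f_N$ for $j=N-1$. Thus
$$\nabla\theta(\xi)=(H_a\xi)\,a,\qquad\eta H_a\xi=\la\theta(\eta),\nabla\theta(\xi)\ra.$$
So $H_a$ is skew-adjoint, and its form is $\la\theta(\xi),\theta(\eta)\ra$. Apply $\delta_\phi$ to $\int\eta H_a\xi$. The variations of $\theta$ contribute nothing, because they are orthogonal to $a$. This leaves $B(\xi,\eta)=\la a,[\theta(\xi),\theta(\eta)]\ra$. The left side of (\ref{jac}) becomes $\int D\la\theta(\zeta),[\theta(\xi),\theta(\eta)]\ra=0$. The same formulas show that $\theta$ identifies $\cE$ with $\cO\otimes\g$.$\qquad\Box$
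\psp

By (\ref{cont}) and (\ref{def}), the equivalence class of $H_a$ is not changed by a substitution $\tilde x=\varphi(x),\ \tilde u=u/\varphi'$, nor by $(a,u)\mapsto(\lambda(x)a,\,u/\lambda(x))$.

For an admissible pair and generic $x$, the vectors $e_0,...,e_j$ span $\Pi_j$ for $1\leq j\leq n$. So $H(\g,\Pi)$ is Hamiltonian. A change of the basis $X,Y$ is a M\"obius transformation of $x$ together with a rescaling of $a$, and it gives an equivalent operator. Moreover,
\begin{equation}\label{lead}
e_n\equiv u^{n-1}(\ad a)^{n-1}Y\pmod{\Pi_{n-1}},\qquad\mbox{so}\qquad f_N=c(x)\,u^{3-N}.
\end{equation}
The function $c(x)$ is constant if $[Y,\Pi_j]\subset\Pi_j$ for $2\leq j<n$.

Now we give the examples. Let $\fk$ be a Lie algebra and let $V$ be an orthogonal $\fk$-module. The {\it double extension} $\fd(\fk,V)=\fk\oplus V\oplus\fk^*$ is the following metric Lie algebra. The spaces $\fk$ and $\fk^*$ are isotropic, dual to each other, and orthogonal to $V$. The subalgebra $\fk$ acts naturally on $V$ and $\fk^*$. Furthermore, $[V\oplus\fk^*,\fk^*]=0$, and for $w,w'\in V$, the element $[w,w']\in\fk^*$ is $g\mapsto\la gw,w'\ra$.

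Let $E,h,F$ be the standard basis of $sl_2$. For $k\geq1$, let $V_k$ be its irreducible module of dimension $2k+1$, with an invariant symmetric form and a lowest weight vector $y$. Put $y_j=E^{j-1}y$. Let $\fs$ be a simple Lie algebra of type $B_2$ or $G_2$, with any nonzero invariant form. With respect to a principal $sl_2$, we have $\fs=sl_2\oplus V_k$, where $k=3$ or $5$, respectively. We define five kinds of pairs.

\begin{description}
\item[$(T_P)$] Let $P$ be an odd polynomial of degree $N-2$. Let $V=\C[t]/(P)$, where $\la g_1,g_2\ra$ is the sum of the residues of $g_1(t)g_2(-t)/P(t)$. Take $\g=\fd(\C X,V)$, with $X$ acting as $t$, and $Y=1\in V$.
\item[$(A^k)$] $\g=\fd(\C E+\C h,V_k)$, \ $X=E+y$, \ $Y=h/2$.
\item[$(S^k)$] $\g=\fd(sl_2,V_k)$, \ $X=E+y$, \ $Y=F$.
\item[$(A^{\fs})$] $\g=\fs\oplus\C z$ is an orthogonal sum, with $z$ central and $\la z,z\ra=-\la h,h\ra/4$. Take $X=E+y$ and $Y=h/2+z$.
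\item[$(S^{\fs})$] $\g=\fs\oplus sl_2$, and $E,h,F$ denotes the diagonal triple. The form on the second summand is chosen to make the diagonal isotropic. Take $X=E+y$ and $Y=F$.
\end{description}

These pairs are admissible. For $(T_P)$, we have $\Pi_j=\spn(X,1,...,t^{j-1})$ for $j\leq n$. In the other cases, all eigenvalues of $\ad h$ are at least $-2k$, and so $[y,y_j]=0$ for $j\leq k$. Thus for $1\leq j\leq k+1$,
$$\begin{array}{lll}\Pi_{j+1}=\spn(Y,E,y_1,...,y_j),&n=k+2&\mbox{in type }A,\\ \Pi_{j+2}=\spn(E,h,F,y_1,...,y_j),&n=k+3&\mbox{in type }S.\end{array}$$
These spaces are isotropic for $j\leq k$, while $\la y_{k+1},y_{k+1}\ra\neq0$.

Replacing $E,y$ by $\lambda E,\lambda y$ keeps $\Pi$ and multiplies $\la y_{k+1},y_{k+1}\ra$ by $\lambda^{2k+2}$. So the pairs $(A^k)$ and $(S^k)$ depend only on $k$, and are isomorphic to their rescalings $(\g,c\la\cdot,\cdot\ra,\Pi)$. In the pairs $(A^{\fs})$ and $(S^{\fs})$, the choice of the triple and of $y$ is immaterial, by conjugation and rescaling of $X$. They depend on the form of $\fs$, and rescaling it multiplies $H(\g,\Pi)$ by a constant.
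\psp

{\bf Proposition 3.2}. {\it The operators of $(T_P)$, $(A^k)$, $(S^k)$ are constant multiples of the operators} (b), (c), (d) {\it in Theorem 1.2.}
\psp

{\it Proof}. Along a given function $u(x)$, the solutions of $H(\g,\Pi)\xi=0$ are $\xi=\la a,\sgm\ra$, where $(d+\ad a)\sgm=0$. All the leading coefficients are constant multiples of $u^{3-N}$. So it suffices to show that the listed operators kill these $\xi$. We compute modulo $\fk^*$, with $w\in V$, and use $dx=1/u$.

For $(T_P)$, write $\sgm\equiv\alpha X+x\alpha Y+w$. Then $\alpha$ is constant and $(d+t)w=-\alpha Y/u$. Since $D\xi=\la Y,w\ra$, the function $uP(d)D\xi$ is a constant.

For $(A^k)$, write $\sgm\equiv\alpha Y+\beta(E+y)+w$ and $\omega=\alpha-x\beta$. Then
$$d\alpha=0,\qquad d\beta=\omega,\qquad(d+E+xY)w=-(k+1)\omega y.$$
The first two equations give $(D^2+D\circ xu+u)\omega=0$, that is, $Q^*u\omega=0$. We also have $Q(\nabla)a=(k+1)y$. So $Q\xi=(k+1)\la y,w\ra$ is a constant multiple of the $y_{2k+1}$-component of $w$. By the third equation, $(d-kx)\cdots(d+kx)$ maps this component to a constant multiple of $\omega$.

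For $(S^k)$, write $\sgm\equiv\alpha(E+y)+\beta h+\gamma F+w$. Then
$$d\alpha=2\beta,\quad d\beta=x\alpha-\gamma,\quad d\gamma=-2x\beta,\quad(d+E+xF)w=-(2k+2)\beta y.$$
The first three equations give $Du(d^2-4x)\beta=2u\beta$, that is, $Q^*u\beta=0$. We also have $Q(\nabla)a=(2k+2)y$. Since $Fy_{j+1}=j(2k+1-j)y_j$, the last equation shows that $G_{2k+1}\la y,w\ra$ is a constant multiple of $\beta$.$\qquad\Box$

\section{Classification I}

In this section, we shall prove Theorem 1.1. We need two lemmas on graded Lie algebras.
\psp

{\bf Lemma 4.1} (Vergne [Ve]). {\it Let $\fm=\bigoplus_{j=1}^r\fm_j$, $r\geq3$, be a graded Lie algebra generated by $\fm_1$, with $\dim\fm_1=2$ and $\dim\fm_j=1$ for $2\leq j\leq r$. Let $\ell\subset\fm_1$ be the line that commutes with $\fm_2$. Then $[\ell,\fm_j]=0$ for $2\leq j\leq r-2$, and also for $j=r-1$ if $r$ is even.}
\psp

{\it Proof}. Take $0\neq z_1\in\ell$ and a generic $X\in\fm_1$. Then $z_j=(\ad X)^{j-1}z_1$ spans $\fm_j$ for $j\geq2$. Suppose that $j$ is minimal with $[z_1,z_j]=cz_{j+1}\neq0$. Applying $\ad X$, we get $[z_i,z_l]=0$ for $i+l\leq j$, and $[z_i,z_{j+1-i}]=(-1)^{i-1}cz_{j+1}$. So $j$ is even by skew-symmetry, and $j\geq4$.

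Assume $j+2\leq r$, and write $[z_i,z_{j+2-i}]=(-1)^{i-1}c_iz_{j+2}$. Applying $\ad X$ again gives $c_i-c_{i+1}=c$. Since $c_{j/2+1}=0$, we have $c_1=jc/2\neq0$. But $z_1$ commutes with $z_2$ and $z_{j-1}$, hence with $z_{j+1}$. This is a contradiction. Thus $r=j+1$ is odd.$\qquad\Box$
\psp

{\bf Lemma 4.2}. {\it Let $\fn$ be a nonabelian metric Lie algebra of odd dimension $N$. Suppose that it has a basis $e_0,...,e_{N-1}$ and is graded by $\deg e_i=i+1-\Delta$, where $\Delta\geq0$ is an integer. Suppose also that $\la e_i,e_j\ra\neq0$ exactly for $i+j=N-1$, and that $\Lambda:e_i\mapsto e_{i+1}$ (with $e_N=0$) is a derivation. Then either $\Delta=2$ and $\fn\cong sl_2$, or}
\begin{equation}\label{fil}
\Delta=0,\quad N\geq5,\quad[e_0,e_1]\neq0,\quad[e_1,e_j]=0\;\;\mbox{\it for }1\leq j\leq N-4.
\end{equation}

{\it Proof}. The center is $\Lambda$-stable, so $e_0$ is not central.

Let $\Delta=0$. Then $[e_0,e_{N-1}]=0$ by degree, and $[e_0,e_{N-2}]=0$ by invariance of the form. So $N\geq5$. Write $[e_0,e_1]=te_2$, and apply Lemma 4.1 to $\C\Lambda\oplus\fn$, where $\ell=\C(e_0-t\Lambda)$. We get $[e_0,e_j]=te_{j+1}$ for $1\leq j\leq N-3$. Hence $t\neq0$, and applying $\Lambda$ gives (\ref{fil}).

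Let $\Delta=1$, so that $\ad e_0$ is diagonal. Write $[e_0,e_1]=\beta e_1$. On $\spn(\Lambda,e_1)$, the eigenvalues of $\ad e_0$ are $0$ and $\beta$. This plane generates all $e_j$ with $j\geq1$. So the eigenvalues on $\fn$ are nonnegative integral multiples of $\beta$. Their sum is zero because $\ad e_0$ is skew. Hence $\beta=0$ and $e_0$ is central, which is absurd.

Let $\Delta\geq2$. The $\Lambda$-stable subspaces are $I_l=\spn(e_l,e_{l+1},...)$. Suppose that $\fn$ is solvable. Then $\Lambda\fn$ lies in the nilradical and $\ad e_0$ is nilpotent, so $\fn$ is nilpotent. Its lower central series consists of spaces $I_l$, whence $[e_0,e_j]\in I_{j+1}$. By degree, $[e_0,e_j]=0$, which is absurd.

So $\fn$ has a nonzero semisimple quotient by its radical. On it, $\Lambda$ is an inner derivation with a one-dimensional kernel. Hence the quotient is $sl_2$, the radical is $I_3$, and $\Delta=2$. By degree, $[e_0,e_3]=0$, and $e_0,e_1,e_2$ span a copy of $sl_2$. Write $[e_1,e_0]=-\beta e_0$, where $\beta\neq0$. Repeated application of $\Lambda$ gives $[e_1,e_2]=\beta e_2$ and $[e_1,e_3]=\beta e_3$. A nonzero $e_3$ would be a lowest weight vector of positive weight in a finite-dimensional $sl_2$-module. Thus $N=3$.$\qquad\Box$
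\psp

Now let $H$ be a Hamiltonian operator, with the notation of Section 2. Let $o\geq0$ be minimal with $f\in\cO_o$. The next lemma is the key to the nonlinear problem.
\psp

{\bf Lemma 4.3}. {\it Each $f_j$ is a polynomial in $u_{o+1},u_{o+2},...$ over $\cO_o$, of weight at most $N-j$, where $u_{o+i}$ has weight $i$. One can take $m=N+o$, and $2s\leq o$.}
\psp

{\it Proof}. Let $r=\max(s,o)$ and ${\cal P}=\cO_r[u_{r+1},u_{r+2},...]$. Give $u_{r+i}$ the weight $i$. Then $D$ raises weights by at most 1. By (\ref{EL}), all $e_i$ lie in ${\cal P}\otimes\g$. By (\ref{gram}), the Gram determinant of $e_0,...,e_{N-1}$ is $\pm f^{-N}$, a unit of ${\cal P}$. So these vectors form a basis of ${\cal P}\otimes\g$ over ${\cal P}$, and $f_j\in{\cal P}$.

Suppose that $\mu=\max_{j<N}{\rm wt}(f_j)/(N-j)>1$. Filter ${\cal P}\otimes\g$ by
$$\Big\|\sum_jg_je_j\Big\|=\max_j({\rm wt}(g_j)+j\mu).$$
Then $\nabla$ raises $\|\cdot\|$ by at most $\mu$. Since $\mu>1$, it acts ${\cal P}$-linearly on the associated graded module. Its matrix there is the companion matrix of $t^N+\sum_{j<N}(\bar f_j/f)t^j$, where $\bar f_j$ is the part of $f_j$ of weight $(N-j)\mu$. This polynomial is not $t^N$, and ${\cal P}$ is a domain. Hence $\|\nabla^lv\|=l\mu$ for all $l$.

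On the other hand, $\nabla=D+\ad A$ with $A$ of weight 0. So in a basis of $\g$, the coordinates of $\nabla^lv$ have weight at most $l+{\rm const}$. A change of basis alters weights by a bounded amount. This contradicts $\mu>1$.

Thus ${\rm wt}(f_j)\leq N-j$, and $\ptl_if_j\neq0$ implies $i+j\leq N+r$. By (\ref{B}), we may take $m=N+r$. Proposition 2.1 now gives $2s\leq r=\max(s,o)$. Therefore $r=o$.$\qquad\Box$
\psp

{\it The case $o=0$.} Here $s=0$ and $m=N$. So $A=A(x,u)$ and $v=\ptl_0A$. By (\ref{van}),
\begin{equation}\label{filt}
\ptl_0v=[T_0,v]\in\cF_0,\qquad[\cF_i,\cF_j]\subset\cF_{i+j+1}.
\end{equation}
The first relation gives $A=U(x,u)a(x)+b(x)$, with $U_u$ invertible. We take $U$ as the new $u$. Then we remove $b$ by conjugating $\nabla$ with a solution $g(x)\in\exp(\ad\g)$ of $g^{-1}g'=\ad b$. By (\ref{gram}), the operator has become $H_a$.

If $\g$ is abelian, then $H_a$ is quasiconstant. Otherwise, let $\Delta\geq0$ be maximal such that $[\cF_i,\cF_j]\subset\cF_{i+j+1-\Delta}$ for all $i,j$. At a generic point, the associated graded algebra satisfies the hypotheses of Lemma 4.2, with $\Lambda$ induced by $\nabla$.

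If $N=3$, then $\g\cong sl_2$, and $a$ runs along the cone of nilpotent elements. After a change of $x$ and a rescaling, $a=e^{x\ad E}F$. Then $\nabla$ is conjugate to $D+\ad(E+uF)$, with $v=F$. So $H$ is a multiple of $D^3-4uD-2u_1$, which is equivalent to a Virasoro operator.

If $N\geq5$, then (\ref{fil}) holds in the graded algebra. We have $e_1=a'$ and $e_2=a''+u[a,a']$, and $[a,a']$ spans $\cF_2/\cF_1$. Hence
$$a''+c(x)[a,a']\in\spn(a,a')$$
for some function $c(x)$. Take $u-c(x)$ as the new $u$, and remove the term $c(x)a$ from $A$ by conjugation. Now $a''\in\spn(a,a')$. So $a$ moves in a fixed plane $\Pi$, and we may assume $a=X+xY$.

Then $e_1=Y$, and (\ref{fil}) gives $[Y,\cF_j]\subset\cF_{j+1}$ for $j\leq N-4$. If $\cF_j=\cO\otimes\Pi_j$, then $\cF_{j+1}=\cF_j+[a,\cF_j]$. By induction,
\begin{equation}\label{flag}
\cF_j=\cO\otimes\Pi_j,\quad\dim\Pi_j=j+1,\quad\Pi_j^\perp=\Pi_{N-2-j}\qquad\mbox{for }1\leq j\leq N-3.
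\end{equation}
Thus $(\g,\Pi)$ is admissible and $H$ is equivalent to $H(\g,\Pi)$. By Proposition 3.1, the argument for (\ref{flag}) applies to every admissible pair.
\psp

{\it The case $o\geq1$.} Denote the generic base point by $(x^0,u_0^0,u_1^0,...)$, and substitute
$$x=x^0+\varepsilon\tilde x,\qquad u=\sum_{i<o}u_i^0{(x-x^0)^i\over i!}+\varepsilon^o\tilde u.$$
By Lemma 4.3, suitable constant multiples of the transformed operators converge as $\varepsilon\rightarrow0$. The limit $H_0$ arises by keeping the part of weight $N-j$ in each $f_j$, and by freezing $x,u_0,...,u_{o-1}$. It is Hamiltonian and depends only on $w=\tilde u_o$ and its derivatives. Hence
$$K=D^o\circ H_0\circ(-D)^o$$
is a Hamiltonian operator in the variable $w$, as one sees by using the test functions $(-D)^o\xi$ in (\ref{jac}). Its order is $N+2o$. Its leading coefficient is $\pm f$, viewed as a nonconstant function of $w$ alone. So the previous case applies to $K$.

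The operator $K$ kills $1,x,...,x^{o-1}$. By Proposition 2.1, these functions give $o$ independent central elements of its Lie algebra. If $z$ is the first of them, then $1=\la v,z\ra=U_w\la a(x),z\ra$. So $U$ is affine in $w$. Consequently, all the changes of variables that normalize $K$ are affine in $w$.

The leading coefficient of a quasiconstant or Virasoro operator does not depend on the field. So $K$ is equivalent to some $H(\g,\Pi)$. This $\g$ is generated by two elements, and its center $[\g,\g]^\perp$ has dimension at most 2. Hence $o\leq2$. Moreover, (\ref{lead}) gives
\begin{equation}
f=c\,(u_o+b)^{3-N-2o},\qquad b,c\in\cO_{o-1}.
\end{equation}

If $o=2$, the vector field $\ptl_x+u_1\ptl_0-b\ptl_1$ lies in the contact planes. Take independent first integrals $\tilde x,\tilde u$ of it, with $\ptl_1\tilde x\neq0$. They define a contact transformation with $D(\tilde x)=(u_2+b)\ptl_1\tilde x$. By (\ref{cont}), the new leading coefficient lies in $\cO_1$.

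If $o=1$, take $\tilde u=x$, and let $\tilde x$ be a first integral of $\ptl_x-b\ptl_0$. Then $D(\tilde x)=(u_1+b)\ptl_0\tilde x$ and $\rho=-1/(u_1+b)$. The new leading coefficient lies in $\cO_0$. So every Hamiltonian operator is reduced to the case $o=0$.
\psp

Finally, consider a contact transformation between two operators with $o=0$ and $N>1$. By (\ref{cont}), $\ptl_1\tilde x=0$. So it is a point transformation, and $\rho D(\tilde x)$ is its Jacobian. Using (\ref{cont}) again, we get $\ptl_0\tilde x=0$. Thus it has the form considered in Remark 2.2, and it preserves the metric Lie algebra with its flag. In particular, equivalent operators $H(\g,\Pi)$ have isomorphic pairs. The converse statements were proved in Section 3. This completes the proof of Theorem 1.1.

\section{Classification II}

In this section, we shall determine the admissible pairs. Let $(\g,\Pi)$ be one with $N\geq7$. Recall that $\Pi$ generates $\g$ and that (\ref{flag}) holds.

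We shall use Lemma 4.1 in the following form. Let $\Psi_0\subset\cdots\subset\Psi_r$ be subspaces of $\g$, with $r\geq2$ even, $\dim\Psi_1/\Psi_0=2$, and $\dim\Psi_j/\Psi_{j-1}=1$ for $j\geq2$. Assume that
\begin{equation}\label{psi}
[\Psi_0,\Psi_j]\subset\Psi_j\;\;(0\leq j\leq r),\qquad\Psi_{j+1}=\Psi_j+[\Psi_1,\Psi_j]\;\;(1\leq j<r).
\end{equation}
By the Jacobi identity, $[\Psi_i,\Psi_j]\subset\Psi_{i+j}$ for $i+j\leq r$. If $r\geq4$, Lemma 4.1 gives a $\Psi_0$-stable line $\ell\subset\Psi_1/\Psi_0$. Its representatives preserve $\Psi_j$ for $2\leq j<r$, and the other elements of $\Psi_1$ map $\Psi_j/\Psi_{j-1}$ onto $\Psi_{j+1}/\Psi_j$. Suppose that an element of $\Psi_0$ has the eigenvalue $\theta'$ on $\ell$, and $\theta$ on the quotient of $\Psi_1/\Psi_0$ by $\ell$. Then
\begin{equation}\label{eig}
\mbox{its eigenvalue on }\Psi_j/\Psi_{j-1}\mbox{ is }\theta'+(j-1)\theta\qquad(2\leq j\leq r).
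\end{equation}
For $r=2$, this holds with the two eigenvalues taken in either order.

First take $\Psi_0=0$, $\Psi_j=\Pi_j$ and $r=N-3$. We obtain a distinguished line $\C Y\subset\Pi$ such that $[Y,\Pi_j]\subset\Pi_j$ for $2\leq j\leq N-4$. Let $X\in\Pi\setminus\C Y$.

Next take
\begin{equation}\label{second}
\Psi_0=\C Y,\qquad\Psi_j=\Pi_{j+1},\qquad r=N-5.
\end{equation}
Condition (\ref{psi}) holds since $\Pi_2=\Pi+\C[X,Y]$. The form is nondegenerate on the line $\Pi_n/\Pi_{n-1}$, so $\ad Y$ acts on it by zero. By (\ref{eig}), the eigenvalues of $\ad Y$ on $\Pi_2/\C Y$ are $\theta$ and $\theta'=-(n-2)\theta$. If $\theta=0$, then $(\ad Y)^2X\in\C Y$. So there are three cases:
$$\mbox{(T)}\;\;(\ad Y)^2X=0;\qquad\mbox{(A)}\;\;\theta\neq0;\qquad\mbox{(S)}\;\;0\neq(\ad Y)^2X\in\C Y.$$

{\bf Proposition 5.1}. {\it In case} (T), {\it the pair is $(T_P)$ for some $P$.}
\psp

{\it Proof}. Put $b_j=(\ad X)^jY$. Then $\la b_i,b_j\ra$ vanishes for $i+j<N-3$ and is nonzero for $i+j=N-3$. So $V=\spn(b_0,...,b_{N-3})$ is nondegenerate. It is orthogonal to $X$, and $V^\perp=\spn(X,X^*)$ with $X^*$ isotropic and $\la X,X^*\ra=1$.

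Consider the alternating form $\tau(p,q,w)=\la[p,q],w\ra$. To each nonzero coefficient of one of the forms
$$\tau(b_i,b_j,b_l),\qquad\tau(X^*,b_i,b_j),\qquad\tau(X^*,X,b_j),$$
attach the number $i+j+l-N+4$, $(i+j+1)/2$ or $j+1$, respectively. We claim that there are no such coefficients. Otherwise, let $\Delta$ be the least of these numbers. Since $b_j\in\Pi_{j+1}$, it follows from (\ref{flag}) that $\tau(b_i,b_j,b_l)=0$ for $i+j+l\leq N-5$. So $\Delta\geq0$. Set
$$\deg X=1,\qquad\deg b_j=j+1-\Delta,\qquad\deg X^*=N-2-2\Delta.$$
Every nonzero coefficient of $\la\cdot,\cdot\ra$ or $\tau$ has total degree at least $N-1-2\Delta$. Keep only those of exactly this degree. This is a limit of rescalings, so it defines a graded metric Lie algebra $\g^0$. In $\g^0$, one of the above coefficients is still nonzero, $[X,b_j]=b_{j+1}$ for $j<N-3$, and $(\ad Y)^2X=0$. The elements $X,Y$ generate $\g^0$, because $\tau(X,b_0,b_{N-4})\neq0$.

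Since $N$ is odd, the part of $\g^0$ of degree 0 has dimension at most 1. If $\g^0$ were not solvable, its semisimple quotient would therefore be $sl_2$. The images of $X$ and $Y$ would have degrees $1$ and $-1$, contrary to $(\ad Y)^2X=0$. So $\g^0$ is solvable. The operator $\ad X$ is nilpotent by degree, and $\ad Y$ is nilpotent because it is so on the generators. Hence $\g^0$ is nilpotent.

The ideal $I=\C Y+[\g^0,\g^0]$ has codimension 1 and contains $V$. The line $I^\perp$ is central. The center of a nonabelian nilpotent Lie algebra with two generators lies in its derived algebra. So $I^\perp\subset I$ is isotropic. It is orthogonal to $V$ but not to $X$, whence $I^\perp=\C X^*$.

Thus $X^*$ is central in $\g^0$, the surviving coefficient is some $\tau(b_i,b_j,b_l)$, and $\Delta$ is an integer. So $I/I^\perp\cong V$ is a nonabelian algebra as in Lemma 4.2, with $\Lambda=\ad X$. Its dimension is at least 5, so the lemma gives $[b_0,b_1]\neq0$. This contradicts (T), and the claim follows.

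The claim says that $\g=\fd(\C X,V)$. The skew operator $\ad X$ on $V$ has the cyclic vector $Y$ and an odd characteristic polynomial $P$. The functional $g\mapsto\la gY,Y\ra$ on $\C[t]/(P)$ vanishes in degrees below $N-3$. After rescaling $P$, it is the residue functional of $(T_P)$.$\qquad\Box$
\psp

The exceptional algebras enter through the following observation.
\psp

{\bf Lemma 5.2}. {\it Let a metric Lie algebra $\fs$ be the orthogonal sum of a subalgebra $\fa\cong sl_2$ and an $\fa$-module $V_k$, where $k\geq3$. Then $\fs$ is simple of type $B_2$ or $G_2$, and $\fa$ is principal.}
\psp

{\it Proof}. A proper nonzero ideal would be $\fa$ or $V_k$. Its orthogonal complement would be an ideal commuting with it, which is false. So $\fs$ is simple. The centralizers of $h$ and $E$ have dimension 2. Hence $\fs$ has rank 2, and $E$ is regular. Finally, $\dim\fs\geq10$.$\qquad\Box$
\psp

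{\bf Proposition 5.3}. {\it In case} (A) {\it with $N\geq13$, the pair is $(A^k)$, or it is $(A^{\fs})$ with $\fs$ of type $G_2$.}
\psp

{\it Proof}. Rescale $Y$ so that $\theta=1$, and put $k=n-2\geq4$. Then $\Pi_2$ has a basis of eigenvectors $Y,E,y$ of $\ad Y$, with weights $0,1,-k$. We may assume $X=E+y$. Since these vectors generate $\g$, the operator $\ad Y$ is diagonalizable.

Put $y_j=(\ad E)^{j-1}y$. The line $\ell$ of (\ref{second}) is spanned by $y$. So $\Pi_{j+1}=\spn(Y,E,y_1,...,y_j)$ for $j\leq2k$. The quotient $\g/\Pi_{N-4}$ is dual to $\Pi_2$. Hence the weights of $\g$ are
$$-k,\,-k+1,\,...,\,k\qquad\mbox{together with}\qquad1,\,0,\,0,\,-1.$$
As $y_{k+1}$ spans $\Pi_n/\Pi_{n-1}$, we have $\la y_{k+1},y_{k+1}\ra\neq0$. Therefore $V=\spn(y_1,...,y_{2k+1})$ is nondegenerate. It is stable under $Y$ and $E$. It is orthogonal to them, by invariance and the isotropy of $\Pi_2$.

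Take $F'\in V^\perp$ of weight $-1$ with $\la E,F'\ra=1$. Set $h'=[E,F']\in V^\perp$ and $\kappa=\la h',h'\ra$. By invariance, $\la h',Y\ra=1$ and $[h',E]=\kappa E$. So $z=h'-\kappa Y$ commutes with $Y$ and $E$. It preserves the weight space $\C y$, hence acts on $V$ by a scalar. This scalar is zero because $\ad z$ is skew. Thus $z$ is central, and $\la z,z\ra=-\kappa$. Note also that $[F',y]=0$ by weight.

If $\kappa\neq0$, then $\g=\fs\oplus\C z$ with $\fs=z^\perp=\spn(E,h',F')\oplus V$. Here $\spn(E,h',F')\cong sl_2$ and $V\cong V_k$. By Lemma 5.2, $\fs$ is of type $G_2$. Since $Y=h'/\kappa-z/\kappa$ is isotropic, the pair is $(A^{\fs})$.

If $\kappa=0$, then $\fb=\spn(F',z)$ is stable under $Y,E,y$. So it is an isotropic ideal, and $\fb^\perp=V\oplus\fb$ commutes with it. The algebra $\fb^\perp/\fb\cong V$ is graded by $\ad Y$ and has the derivation $\ad E$. By Lemma 4.2 with $\Delta=k+1$, it is abelian. Hence $\g=\fd(\C E+\C Y,V)$, and the pair is $(A^k)$.$\qquad\Box$
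\psp

In case (S), rescale $X$ so that $F=Y$ and $h=[X,Y]$ satisfy $[h,F]=-2F$. Morozov's lemma ([J], Ch. III, \S11) states that, in any finite-dimensional Lie algebra of characteristic 0, elements with $[h,F]=-2F$ and $h\in[\g,F]$ belong to an $sl_2$-triple $E,h,F$. Let $\fa$ be its span. Then
\begin{equation}\label{W}
X=E+W\qquad\mbox{with}\qquad[F,W]=0.
\end{equation}

{\bf Proposition 5.4}. {\it In case} (S) {\it with $N\geq13$, the pair is $(S^k)$ or $(S^{\fs})$.}
\psp

{\it Proof}. The only $Y$-stable line in $\Pi_2/\C Y$ is spanned by $h$. So it is the line $\ell$ of (\ref{second}), and $[h,\Pi_j]\subset\Pi_j$ for $3\leq j\leq N-5$. The $h$-weights occurring in $W$ are nonpositive. Hence $E,W\in\Pi_3$. Since $\Pi\not\subset\fa$, we have $\Pi_3=\fa\oplus\C W$.

The centralizer $\spn(F,W)$ of $F$ in $\Pi_3$ is $h$-stable. After adding a multiple of $F$ to $X$, we thus have $X=E+y$, where $y$ is a lowest weight vector of some weight $-p\leq0$.

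Now take $\Psi_0=\spn(F,h)$, $\Psi_j=\Pi_{j+2}$ and $r=N-7$. For a weight vector $w\in\Psi_j$ with $1\leq j<r$, the two terms of $[X,w]=[E,w]+[y,w]$ have different weights. So both lie in $\Psi_{j+1}$, and (\ref{psi}) holds. The line $\ell$ is spanned by $E$ or by $y$. The eigenvalue of $h$ on $\Pi_n/\Pi_{n-1}$ is zero. By (\ref{eig}), the first possibility gives $2=p(n-3)$, which is impossible for $n\geq6$. So $\ell$ is spanned by $y$, and $p=2k$ with $k=n-3\geq3$.

Thus $y$ generates an $\fa$-module $V\cong V_k$, and $y_{k+1}$ spans $\Pi_n/\Pi_{n-1}$. Hence $V$ is nondegenerate. The six-dimensional module $V^\perp$ contains the isotropic subalgebra $\fa$. So $V^\perp=\fa\oplus\fa'$, where $\fa'$ is an isotropic copy of the adjoint module. Let $g\mapsto g'$ be an isomorphism of modules $\fa\rightarrow\fa'$.

Since $k\geq3$, the module $V$ does not occur in $V^\perp\otimes V^\perp$. So $V^\perp$ is a subalgebra, and it preserves $V$. The module $V$ occurs once in $\fa\otimes V$. Hence $g'$ acts on $V$ as $\lambda g$, for some constant $\lambda$. The kernel $\fb=\{g'-\lambda g\mid g\in\fa\}$ of the action of $V^\perp$ on $V$ is an ideal of $\g$.

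If $\lambda\neq0$, then $\fb$ is nondegenerate, and $\g=\fb^\perp\oplus\fb$. Both projections of $\fa$ are injective. So $\fb\cong sl_2$, and $\fb^\perp$ satisfies the hypotheses of Lemma 5.2. The pair is $(S^{\fs})$.

If $\lambda=0$, then $\fb=\fa'$ is an isotropic ideal. By Lemma 4.2 with $\Delta=k+1$, the algebra $\fb^\perp/\fb\cong V$ is abelian. Hence $\g=\fd(\fa,V)$, and the pair is $(S^k)$.$\qquad\Box$
\psp

Theorem 1.2 follows from Theorem 1.1 and Propositions 3.2, 5.1, 5.3 and 5.4. The operators in (e) come from $(S^{B_2})$, $(A^{G_2})$ and $(S^{G_2})$.
\psp

{\bf Remark 5.5}. The classes (a)--(e) are disjoint, since they are separated by $\g$ and by the cases (T), (A), (S). Distinct multiples of an operator in (e) are inequivalent, because the ratio of the form of $\fs$ to its Killing form is an invariant.

\section{Classification III}

In this section, we shall prove Theorem 1.3. Let $H$ be translation invariant, of order $N\geq7$, and not equivalent to a quasiconstant operator. By Theorem 1.1, it is equivalent to some $H(\g,\Pi)$. The translations give a nontrivial local one-parameter group of contact symmetries of $H(\g,\Pi)$. In case (T), the theorem follows from Propositions 5.1 and 3.2. We shall show that no such group exists in cases (A) and (S).

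Let ${\cal K}$ be the Killing form of $\g$. In case (A), normalize $\theta=1$. Then $\g$ is generated by eigenvectors of $\ad Y$ with the eigenvalues $0,1,2-n$. So all eigenvalues are integers, and ${\cal K}(Y,Y)>0$. In case (S), equation (\ref{W}) gives ${\cal K}(Y,Y)=0$ and ${\cal K}(X,Y)={\cal K}(E,F)>0$.

An automorphism of the pair preserves the distinguished line. So it acts on $\Pi$ by
$$Y\mapsto\beta Y,\qquad X\mapsto\alpha X+\gamma Y.$$
The nonzero number $\la(\ad X)^{n-1}Y,(\ad X)^{n-1}Y\ra$ depends only on $Y$ and on $X$ modulo $Y$. Hence $\alpha^{2n-2}\beta^2=1$.

In case (A), invariance of ${\cal K}(Y,Y)$ gives $\beta^2=1$, and invariance of ${\cal K}(X,Y)$ then determines $\gamma$. In case (S), invariance of ${\cal K}(X,Y)$ gives $\alpha\beta=1$, and invariance of ${\cal K}(X,X)$ determines $\gamma$. Since $n\geq3$, the automorphisms of the pair induce a finite group on $\Pi$ in both cases.

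By the end of Section 4, a contact symmetry has the form $\tilde x=\varphi(x),\ \tilde u=U(x,u)$. By Remark 2.2, the lines $\C a(x)$ and $\C a(\varphi(x))$ are conjugate under the above finite group. For a symmetry in a one-parameter group, this forces $\varphi(x)=x$.

Next, $v=U_u\tilde v$ gives ${\cal K}(a,a)=U_u^2\,{\cal K}(a,a)$. The polynomial ${\cal K}(a(x),a(x))$ is nonzero, so $U_u=1$ by continuity. By (\ref{cont}) and (\ref{lead}), we then have $U^{N-3}=u^{N-3}$, and so $U=u$. Thus the one-parameter group is trivial. This contradiction proves Theorem 1.3.

\vspace{1cm}
\noindent{\Large \bf References}

\begin{description}

\item[{[A]}] A. M. Astashov, Normal forms of Hamiltonian operators in field theory, {\it Dokl. Akad. Nauk SSSR} {\bf 270} (1983), 1033-1037.

\item[{[AV]}] A. M. Astashov and A. M. Vinogradov, On the structure of Hamiltonian operators in field theory, {\it J. Geom. Phys.} {\bf 3} (1986), 263-287.

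\item[{[CD]}] G. Christol and B. Dwork, Modules diff\'erentiels sur des couronnes, {\it Ann. Inst. Fourier} {\bf 44} (1994), 663-701.

\item[{[C]}] D. B. Cooke, Classification results and the Darboux theorem for low-order Hamiltonian operators, {\it J. Math. Phys.} {\bf 32} (1991), 109-119.

\item[{[DKW]}] A. De Sole, V. G. Kac and M. Wakimoto, On classification of Poisson vertex algebras, {\it Transform. Groups} {\bf 15} (2010), 883-907.

\item[{[D]}] I. Dorfman, {\it Dirac Structures and Integrability of Nonlinear Evolution Equations}, Wiley, Chichester, 1993.

\item[{[DS]}] V. G. Drinfeld and V. V. Sokolov, Lie algebras and equations of Korteweg-de Vries type, {\it J. Soviet Math.} {\bf 30} (1985), 1975-2036.

\item[{[GD]}] I. M. Gel'fand and I. Ya. Dorfman, Hamiltonian operators and algebraic structures related to them, {\it Funct. Anal. Appl.} {\bf 13} (1979), 248-262.

\item[{[J]}] N. Jacobson, {\it Lie Algebras}, Interscience, New York, 1962.

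\item[{[MR]}] A. Medina and P. Revoy, Alg\`ebres de Lie et produit scalaire invariant, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 18} (1985), 553-561.

\item[{[M]}] O. I. Mokhov, Hamiltonian differential operators and contact geometry, {\it Funct. Anal. Appl.} {\bf 21} (1987), 217-223.

\item[{[O]}] P. J. Olver, Darboux' theorem for Hamiltonian differential operators, {\it J. Differential Equations} {\bf 71} (1988), 10-33.

\item[{[Ve]}] M. Vergne, Cohomologie des alg\`ebres de Lie nilpotentes. Application \`a l'\'etude de la vari\'et\'e des alg\`ebres de Lie nilpotentes, {\it Bull. Soc. Math. France} {\bf 98} (1970), 81-116.

\item[{[Vi]}] A. M. Vinogradov, Hamiltonian structures in field theory, {\it Dokl. Akad. Nauk SSSR} {\bf 241} (1978), 18-21.

\item[{[Vo]}] J. Vodov\'a, The Darboux coordinates for a new family of Hamiltonian operators and linearization of associated evolution equations, {\it Nonlinearity} {\bf 24} (2011), 2569-2574.

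\item[{[X]}] X. Xu, Quadratic conformal superalgebras, {\it J. Algebra} {\bf 231} (2000), 1-38.

\end{description}
\end{document}
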